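# Localization up to the renormalized band edge in the three-dimensional Anderson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the Anderson model $-\Delta+\lambda V$ on $\mathbb Z^3$ at weak disorder, we determine the renormalized band edge $E_*(\lambda)$ up to $O(\lambda^4)$. It contains a universal term $-\lambda^4\log(1/\lambda)/8\pi^2$. We prove spectral and dynamical localization at all energies below $E_*-K\lambda^4$, with $K$ independent of $\lambda$. Two-sided bounds on the density of states show that this is the whole Lifshitz regime, up to the value of $K$.

## 1. Results

Let $H=-\Delta+\lambda V$ on $\ell^2(\mathbb Z^3)$, where $-\Delta f(x)=\sum_{y\sim x}(f(x)-f(y))$. The $V(x)$ are i.i.d. with a law $\mu$ supported in $[-M,M]$, of mean $0$, variance $1$ and third moment $m_3$. Let $H_\Lambda$ be the restriction of $H$ to a cube $\Lambda$, and let $\mathcal N_\Lambda(E)$ count its eigenvalues $\le E$. The integrated density of states is $N(E)=\lim_{\Lambda\uparrow\mathbb Z^3}\mathbb E\mathcal N_\Lambda(E)/|\Lambda|$. Put $\gamma=(-\Delta)^{-1}(0,0)$.

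### Previous results

The spectrum begins at an energy of order $-\lambda$. How far up does localization extend as $\lambda\to0$? After work of Aizenman [1] and Wang [22], Klopp [14] reached energies of order $-\lambda^{7/6}$. To my knowledge, the best result is that of Elgart [7], who completed a program of Spencer [21]. For even bounded densities he proved localization for
$$E\le-\gamma\lambda^2-\lambda^{4-\epsilon},\qquad \lambda\le\lambda_0(\epsilon).$$
His proof gives a decay rate of order $\sqrt\tau/\log(1/\tau)$ at distance $\tau$ below $-\gamma\lambda^2$. He left open the remaining window up to $-\gamma\lambda^2$, near which the mobility edge is expected.

Recent advances address different questions. They include localization near the bottom of the spectrum for Bernoulli potentials [17], and absolutely continuous spectrum on an open interval, announced in an OpenAI preprint (see [12]). Neither is used here.

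### New results

Define
$$\boxed{E_*=-\gamma\lambda^2+m_3\gamma^2\lambda^3-\frac{\lambda^4}{8\pi^2}\log\frac1\lambda.}$$
The positive constants $c,C,K,\lambda_0$ below depend only on $\mu$, and $0<\lambda\le\lambda_0$.

**Theorem 1.** Suppose $\mu$ has a bounded density. Almost surely, the spectrum of $H$ in $I=(-\infty,E_*-K\lambda^4]$ is pure point, and every eigenfunction $\psi$ with eigenvalue $E\in I$ satisfies
$$\limsup_{|x|\to\infty}\frac{\log|\psi(x)|}{|x|}\le-c\sqrt{E_*-E}.$$
Moreover, $\mathbb E\sup_t|\langle\delta_x,e^{-itH}1_I(H)\delta_y\rangle|\le C_\lambda e^{-c_\lambda|x-y|}$ for some $C_\lambda,c_\lambda>0$.

**Theorem 2.** With no regularity assumption on $\mu$,
$$\tau^{3/2}e^{-C\sqrt\tau/\lambda^2}\le N(E_*-\tau)\le\tau^{3/2}e^{-c\sqrt\tau/\lambda^2}\qquad(K\lambda^4\le\tau\le c\lambda),$$
$$c\tau^{3/2}\le N(E_*+\tau)\le C\tau^{3/2}\qquad(K\lambda^4\le\tau\le1).$$

The first line is the tail predicted by Halperin and Lax [11], up to constants in the exponent. The second is the free Weyl law, up to constants. So the Lifshitz regime ends at $E_*+O(\lambda^4)$, and no term of $E_*$ can be omitted. The Ioffe–Regel heuristic places the mobility edge in this same window. **We do not prove delocalization above it.**

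Both theorems rest on a finite-volume statement. Let $\ell\ge8$ be a power of $2$, and let $H_T=-\Delta+\lambda V$ on $T=(\mathbb Z/\ell\mathbb Z)^3$. Let $E_0$ be its lowest eigenvalue and $u>0$ its ground state, normalized to have average $1$.

**Theorem 3.** There is $g_1>0$ such that, if $g:=\lambda^2\ell\le g_1$, then with probability at least $1-2e^{-c/g}$,
$$|E_0-E_*|\le\ell^{-2}\qquad\text{and}\qquad \tfrac12\le u^2\le2.$$

### Method

The starting point is the idea of Martin and Perkowski [19]. A lattice model with a small i.i.d. potential, viewed at its critical length, is a singular SPDE. It can be analyzed on the lattice itself, using Besov estimates uniform in the mesh and martingale moment bounds. Its renormalization is a shift of the potential. Here the critical length is $\lambda^{-2}$ and the shift is $E_*$. The logarithm corresponds to the logarithmic counterterm of the white-noise Hamiltonian [15].

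We apply this scheme to the logarithm of the exact ground state. The exponential transform is in the spirit of [10], and the splitting into a linear part and a smoother remainder follows [5]. The use of a variance inequality in place of diagrams is inspired by [9, 18].

The classical Wegner estimate loses a factor $\lambda^{-3}$ at the critical scale. In Section 6 we prove one that is uniform in $\lambda$. This is what allows a constant $K$.

Throughout, constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $\mu$.

## 2. Tools

For an edge $e=(e_-,e_+)$ oriented in a positive coordinate direction, write $f_\pm=f(e_\pm)$ and $\nabla f=f_+-f_-$. For any lattice Schrödinger operator $H'$ and real $f,J$, with $J$ finitely supported, expanding both sides gives
$$\langle Jf,H'Jf\rangle=\langle J^2f,H'f\rangle+\sum_e f_-f_+(\nabla J)^2.\tag{1}$$

In Sections 2–4 we work on $T$. The $\ell^p$ norms use counting measure, $\bar f$ is the average of $f$, and $\rho(x)=1+|x|$. On edges, $\rho(e)=\rho(e_-)$.

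**Green's function.** Let $G$ be the inverse of $-\Delta$ on mean-zero functions, extended by zero on constants. Put $\Gamma=G\delta_0$ and $\theta=\nabla\Gamma$. Let $P=\nabla G\nabla^*$, the orthogonal projection onto gradients. We use the standard estimates
$$|\nabla^k\Gamma|\lesssim\rho^{-1-k}\ (k\le3),\qquad\Gamma(0)=\gamma+O(\ell^{-1}),\qquad\Gamma(x)=\frac1{4\pi|x|}+O(|x|^{-2}+\ell^{-1}).\tag{2}$$
They follow from those on $\mathbb Z^3$ [16] by periodizing the heat kernel and splitting the time integral at $\ell^2$. We also use the discrete Sobolev, Morrey and Calderón–Zygmund inequalities:
$$\|f-\bar f\|_6\lesssim\|\nabla f\|_2,\qquad|f(x)-f(x')|\lesssim|x-x'|^{1/2}\|\nabla f\|_6,\qquad\|PF\|_6\lesssim\|F\|_6.\tag{3}$$
The first also holds on cubes.

Let $A_j=\{e:2^j\le\rho(e)<2^{j+1}\}$. Using the Hilbert–Schmidt norm and (2) when $|j-k|\ge2$, and then Schur's test, we get
$$\|1_{A_j}P1_{A_k}\|_{2\to2}\lesssim2^{-3|j-k|/2},\qquad\|\rho^{1/5}PF\|_2\lesssim\|\rho^{1/5}F\|_2.\tag{4}$$

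For conductances $a>0$, define $G_a$ from $\nabla^*a\nabla$ in the same way. Then
$$\nabla G_af=\nabla Gf-P(a-1)\nabla G_af.\tag{5}$$
There is $\epsilon_0\in(0,\frac14]$ such that $\|a-1\|_\infty\le\epsilon_0$ implies
$$|G_a(x,y)|\lesssim1,\qquad\|\nabla G_af\|_6\lesssim\|f\|_2,\qquad\|G_af\|_\infty\lesssim\ell^{1/2}\|f\|_2.\tag{6}$$
The first bound follows from the operator inequality $0\le G_a\le2G$. For the second, absorb the last term of (5) and use $\|\nabla Gf\|_6\lesssim\|\nabla^2Gf\|_2\le\|f\|_2$. The third follows from Morrey's inequality.

**Besov norms.** With $r$ running over the powers of $2$ in $[1,\ell)$, put
$$\|f\|_{B^\alpha}^{60}=\ell^{-3}\sum_{r,i,x}\big|(\ell/r)^\alpha(f(x+r\mathbf e_i)-f(x))\big|^{60}.$$
For $\alpha>1/20$ we have, uniformly in $\ell$,
$$|f(x)-f(x')|\le C_\alpha(|x-x'|/\ell)^{\alpha-1/20}\|f\|_{B^\alpha}.\tag{7}$$
Indeed, let $f_r(x)$ be the average of $f$ over $x+[0,r)^3$. For dyadic $s\le r$, Hölder's inequality gives
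$$|f_r(x+s\mathbf e_i)-f_r(x)|\le(\ell/r)^{1/20}(s/\ell)^\alpha\|f\|_{B^\alpha}.$$
The case $s=r$ controls $f_{2r}-f_r$. Telescope up to $r\asymp|x-x'|$ and expand $x-x'$ in binary.

**Concentration.** For $F:[-M,M]^T\to\mathbb R$, let $D_yF(V)$ be the supremum of $|F(V')-F(V)|$ over $V'$ that differ from $V$ only at $y$. Put $|DF|^2=\sum_y(D_yF)^2$. Let $F^y$ denote $F$ with $V(y)$ resampled. We use the Efron–Stein inequality and its exponential form [3, Theorems 3.1 and 6.7]:
$$\operatorname{Var}F\le\sum_y\mathbb E(F-F^y)_+^2,\qquad\mathbb P(|F-\mathbb EF|>t)\le2e^{-t^2/(2\sup|DF|^2)}.\tag{8}$$

## 3. Regularity of the ground state

Set
$$w=\log u,\qquad X=-\lambda GV,\qquad Y=w-X,\qquad a=u_-u_+.$$
The eigenvalue equation gives the ground state transform
$$u(H_T-E_0)(uf)=\nabla^*a\nabla f.\tag{9}$$
Let
$$\Psi=\|X\|_{B^{0.45}}^{60}+\|Y\|_{B^{0.85}}^{60},$$
and call $V$ *regular* if $\Psi\le4\epsilon$. By (7), we can fix $\epsilon>0$ so small that every regular $V$ satisfies $|u^2-1|\le\epsilon_0$, hence $|a-1|\le\epsilon_0$, and also $|a/u(x)^2-1|\le\epsilon_0$ for all $x$. For regular $V$ and $r=|x-x'|$,
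$$|X(x)-X(x')|+|w(x)-w(x')|\lesssim(r/\ell)^{2/5},\qquad|Y(x)-Y(x')|\lesssim(r/\ell)^{4/5}.\tag{10}$$
From now on $g\le g_1$, with $g_1$ small. In particular $\lambda^2\le1/\ell$.

**Lemma 4.** Fix $x\ne x'$, and put $r=|x-x'|$ and $\partial f=f(x)-f(x')$. At every regular $V$,
$$|D\,\partial X|\lesssim\sqrt g\,(r/\ell)^{1/2},\qquad|D\,\partial Y|\lesssim\sqrt g\,(r/\ell)^{9/10},\qquad|DE_0|\lesssim\sqrt g\,\ell^{-2}.$$

*Proof.* Let $k(z)=\Gamma(x-z)-\Gamma(x'-z)$ and $\rho_x=\rho(\cdot-x)$. Splitting the sums at $|z-x|=4r$ and using (2) gives
$$\|k\|_2\lesssim r^{1/2},\qquad\|k\|_1\lesssim r\ell,\qquad\|\rho_x^{2/5}k\|_2+\|\rho_x^{2/5}\nabla k\|_{6/5}\lesssim r^{9/10}.$$
The first of these proves the claim for $X$.

Given $f$, let $\phi=G_a(u^2f)$. Divide the equation for $\phi$ by $u(x)^2$ and apply $G$:
$$\phi-Gf=G\Big[\Big(\frac{u^2}{u(x)^2}-1\Big)f\Big]-G\nabla^*\Big[\Big(\frac a{u(x)^2}-1\Big)\nabla\phi\Big].$$
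Both round brackets are $O((\rho_x/\ell)^{2/5})$ by (10). Hölder's inequality and (6) therefore give
$$|\partial(G_a(u^2f)-Gf)|\lesssim\omega\|f\|_2,\qquad\omega:=r^{1/2}(r/\ell)^{2/5}.\tag{11}$$

Now let $V'=V+t\delta_y$ with $|t|\le2M$. Write its ground state as $uh$, normalized by $h(y)=1$, and call its energy $E_0'$. By (9),
$$\nabla^*a\nabla h=(E_0'-E_0)u^2h-\lambda t\,u(y)^2\delta_y.$$
Summing over $T$ determines $E_0'-E_0$. With the probability vector $\nu=u^2h/\sum u^2h$, we obtain
$$E_0'-E_0=\frac{\lambda t\,u(y)^2}{\sum u^2h},\qquad h-\bar h=-\lambda t\,u(y)^2G_a(\delta_y-\nu).\tag{12}$$
By (6), $h=1+O(\lambda)$. Hence $\nu\lesssim\ell^{-3}$ and $D_yE_0\lesssim\lambda\ell^{-3}$, which proves the claim for $E_0$.

By (11) and duality, $\partial G_a(u^2\delta_y)=k(y)+k_1(y)$, where $k_1$ is independent of $t$ and $\|k_1\|_2\lesssim\omega$. Applying (11) to $f=\nu/u^2$ gives
$$|\partial G_a\nu|\lesssim\omega\ell^{-3/2}+r\ell^{-2}\lesssim\omega\ell^{-3/2}.$$
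The change in $\partial w$ is $\partial\log h=(1+O(\lambda))\partial h$, and the change in $\partial X$ is $-\lambda tk(y)$. Thus
$$D_y\partial Y\lesssim\lambda\big(\lambda|k(y)|+|k_1(y)|+\omega\ell^{-3/2}\big).$$
Since $\lambda\le\ell^{-1/2}\le(r/\ell)^{2/5}$, the $\ell^2$ norm in $y$ is $\lesssim\lambda\omega=\sqrt g\,(r/\ell)^{9/10}$. ∎

Write $\Psi=\ell^{-3}\sum_jW_j^{60}$, where the $W_j$ are the weighted increments in the two Besov norms. Let $r_j$ be the length of the $j$-th increment. At regular $V$, Lemma 4 gives
$$|DW_j|\le\sigma_j:=C\sqrt g\,(r_j/\ell)^{1/20},\qquad\ell^{-3}\sum_j\sigma_j^{60}\lesssim g^{30}.$$
Minkowski's and Hölder's inequalities then give, at regular $V$,
$$|D\Psi|\lesssim\ell^{-3}\sum_j\big(|W_j|^{59}\sigma_j+\sigma_j^{60}\big)\lesssim\sqrt g.$$
For small $g_1$ this has two consequences. Put $\zeta=\ell^2(E_0-E_*)$.

- **(C1)** If $\Psi(V)\le3\epsilon$, every one-site modification of $V$ is regular.
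- **(C2)** If $F$ is a fixed Lipschitz function of $(\Psi,\zeta)$ that vanishes for $\Psi\ge3\epsilon$, then $|DF|\lesssim\sqrt g$ at *every* $V$.

For (C2), note that $DF=0$ at non-regular $V$, by (C1).

Let $\chi$ be the continuous piecewise linear function of $\Psi$ equal to $1$ for $\Psi\le2\epsilon$ and to $0$ for $\Psi\ge3\epsilon$. Define $\chi_1\le\chi$ in the same way with thresholds $\epsilon$ and $2\epsilon$.

**Lemma 5.** $\mathbb E\chi\ge3/4$.

*Proof.* The reflection $z\mapsto x+x'-z$ preserves the law of $V$ and exchanges $x$ and $x'$. So each $W_j$ has a symmetric law, and $F=\chi\,(\pm W_j)_+$ vanishes with probability at least $1/2$. By Cauchy–Schwarz and (8),
$$\mathbb EF^{60}\le2\operatorname{Var}(F^{30})\lesssim\mathbb E\big[F^{58}|DF|^2\big].$$
Where $F>0$, the potential is regular and $|DF|\lesssim\sigma_j+\sqrt g\,|W_j|$. By Hölder's inequality,
$$\mathbb EF^{60}\lesssim\sigma_j^{60}+g^{30}\,\mathbb E\big[W_j^{60}1_{\Psi\le4\epsilon}\big].$$
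Summing over $j$ and both signs gives $\mathbb E[\chi^{60}\Psi]\lesssim g^{30}$. Hence $\mathbb P(\epsilon\le\Psi\le2\epsilon)\lesssim g$.

Put $q=\mathbb E\chi_1$. By (C2) and (8),
$$q(1-q)=\operatorname{Var}\chi_1+\mathbb E[\chi_1(1-\chi_1)]\lesssim g.$$
So $q\notin[\frac14,\frac34]$ whenever $g\le g_1$. For fixed $\ell$, the quantity $q$ is continuous in $\lambda$, because the ground state is simple. It equals $1$ at $\lambda=0$. Therefore $q>3/4$. ∎

## 4. The ground state energy

**Lemma 6.** Let $\varphi(V)$ be invariant under translations of $T$ and under $z\mapsto-z$. Suppose that $|\varphi|\le1$, that $|D\varphi|\lesssim\sqrt g$, and that $\varphi=0$ when $\Psi\ge3\epsilon$. Then
$$|\mathbb E[\varphi(E_0-E_*)]|\lesssim\lambda^2/\ell.$$

*Proof.* For a function $f$, put $d=f-f(0)$, and put $b=d_-+d_+$ on edges. Until Step 3 we take $f=w$, so that $a/u(0)^2=e^b$. Let $\beta=e^b-1$. For regular $V$, (5) gives
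$$R:=u(0)^2G_a(0,0)=G_{e^b}(0,0)=\langle\theta,(1+P\beta P)^{-1}\theta\rangle.\tag{13}$$

**Step 1: reduction to $R$.** We show that
$$\mathbb E[\varphi E_0]=\mathbb E\big[\varphi\,u(0)(-\lambda^2R+m_3\lambda^3R^2)\big]+O(\lambda^2/\ell).\tag{14}$$

Averaging the eigenvalue equation gives $E_0=\lambda\overline{Vu}$. Hence $\mathbb E[\varphi E_0]=\lambda\mathbb E[\varphi\,v\,u(0)]$, where $v=V(0)$.

A superscript $\circ$ means that $V(0)$ is set to $0$. Such quantities are independent of $v$. If $\varphi$ or $\varphi^\circ$ is nonzero, then $V$ and $V^\circ$ are both regular by (C1). Translation invariance gives
$$\mathbb E|\varphi-\varphi^\circ|\le(\ell^{-3}\mathbb E|D\varphi|^2)^{1/2}\lesssim\lambda/\ell.$$
So we may exchange $\varphi$ and $\varphi^\circ$ in this step.

Apply (12) at $V^\circ$ with $y=0$ and $t=v$. By (6), both $G_{a^\circ}\nu$ and $\ell^{-3}G_{a^\circ}u^\circ$ are uniformly $O(1/\ell)$. Therefore
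$$h=1+\lambda vh_1+O(\lambda/\ell),\qquad h_1=u^\circ(0)^2\big(G_{a^\circ}(0,0)-G_{a^\circ}(\cdot,0)\big),$$
and
$$u(0)=\frac{u^\circ(0)}{\overline{u^\circ h}}=\frac{u^\circ(0)}{1+\lambda vR^\circ+O(\lambda/\ell)}.$$
Expand this fraction to second order and integrate over $v$. Since $\lambda^3\le\lambda/\ell$, we obtain (14) with $\varphi^\circ,u^\circ,R^\circ$ on the right.

It remains to remove the superscripts. We have $e^b=e^{b^\circ}h_-h_+$, and (13) has bounded first and second derivatives in $\beta$ on $\|\beta\|_\infty\le\frac12$. Thus, for $k=1,2$,
$$u(0)R^k=u^\circ(0)(R^\circ)^k+\lambda vB_k+O(1/\ell),$$
with $B_k$ bounded and independent of $v$. The middle term, multiplied by $\varphi^\circ$, has mean zero. This proves (14).

**Step 2: expansion of $R$.** Suppose $|f_1|\lesssim(\rho/\ell)^{2/5}$ and $|f_2|\lesssim(\rho/\ell)^{4/5}$. By (2),
$$\|\rho^{1/5}f_1\theta\|_2\lesssim\ell^{-3/10},\qquad\|\rho^{-1/5}f_2\theta\|_2\lesssim\ell^{-7/10}.$$
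Together with (4), this gives
$$|\langle f_1\theta,f_2\theta\rangle|+|\langle P(f_1\theta),f_2\theta\rangle|+\sum_e(\rho/\ell)^{2/5}|P(f_1\theta)|^2\lesssim1/\ell.\tag{15}$$

With $S=P\beta P$, insert
$$(1+S)^{-1}=1-S+S^2-S^3+S^2(1+S)^{-1}S^2$$
in (13). The last two terms contribute $O(\sum|\beta||P(\beta\theta)|^2)=O(1/\ell)$. Expanding $\beta$ in $b$, and using (10) and (15), we get
$$R=\gamma-\sum_e\theta^2b-\tfrac12\sum_e\theta^2b^2+\|P(b\theta)\|_2^2+O(1/\ell).\tag{16}$$
In particular, $|R-\gamma|\lesssim\ell^{-2/5}$.

The reflection exchanging $0$ and $x$ gives
$$\mathbb E[\varphi u(0)d(x)]=-\mathbb E[\varphi u(0)e^{d(x)}d(x)].$$
Averaging the two sides,
$$\mathbb E[\varphi u(0)d(x)]=-\tfrac12\mathbb E[\varphi u(0)d(x)^2]+O((|x|/\ell)^{6/5}).$$
Use this for the linear term of (16). The result is
$$\mathbb E[\varphi u(0)(R-\gamma)]=\mathbb E[\varphi u(0)Q(w)]+O(1/\ell),\tag{17}$$
where $Q$ is the quadratic form
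$$Q(f)=\|P(b\theta)\|_2^2-\sum_e\theta^2d_-d_+.$$
Write $Q(\cdot,\cdot)$ for its polarization. By (10) and (15),
$$Q(w)-Q(X)=Q(w+X,Y)=O(1/\ell).$$
So we may replace $w$ by $X$ in (17).

**Step 3: the mean of $Q(X)$.** Now $d=X-X(0)$. Then
$$\Delta d=\lambda(V-\bar V),\qquad\mathbb Ed(x)^2\lesssim\lambda^2|x|,\qquad\mathbb E[d(x)\Delta d(x)]=\lambda^2(\Gamma(x)-\Gamma(0)).$$
Direct expansion gives $\nabla^*(b\theta)=-\Delta(d\Gamma)+\Theta$, where
$$\Theta=\Gamma\Delta d-d\Delta\Gamma=\Gamma\Delta d-\ell^{-3}d.$$
In particular $\Theta$ has mean zero, and $P(b\theta)=\nabla(d\Gamma)+\nabla G\Theta$. By (1),
$$\|\nabla(d\Gamma)\|_2^2=\sum_e\theta^2d_-d_+-\sum_x\Gamma^2d\,\Delta d.$$
We obtain the exact formula
$$Q(X)=\sum_x\Gamma^2d\,\Delta d-2\ell^{-3}\sum_x\Gamma d^2+\langle\Theta,G\Theta\rangle.$$

The first term has mean $\lambda^2\sum\Gamma^3-\lambda^2\Gamma(0)\sum\Gamma^2$. The second has mean $O(\lambda^2)$. For the third, write $\Theta=\lambda\Gamma V+\Theta_1$ with $\Theta_1=-\lambda\bar V\Gamma-\ell^{-3}d$. We have
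$$\mathbb E\|\Theta_1\|_2^2\lesssim\lambda^2\ell^{-2},\qquad\|G\|_{2\to2}\lesssim\ell^2,\qquad\mathbb E\|G(\Gamma V)\|_2^2=\|\Gamma\|_2^4\lesssim\ell^2.$$
So the third term has mean $\lambda^2\Gamma(0)\sum\Gamma^2+O(\lambda^2)$. The terms with $\sum\Gamma^2$ cancel, and (2) gives
$$\mathbb EQ(X)=\lambda^2\sum_x\Gamma^3+O(\lambda^2)=\frac{\lambda^2\log\ell}{16\pi^2}+O(\lambda^2).\tag{18}$$

**Step 4: decorrelation.** Let $\mathsf n_j(f)^2=\sum_{e\in A_j}\theta^2(d_-^2+d_+^2)$. By (4),
$$|Q(f,f')|\lesssim\sum_{j,k}2^{-3|j-k|/2}\,\mathsf n_j(f)\,\mathsf n_k(f').$$
By (2),
$$\mathbb E\,\mathsf n_k(X)^2\lesssim\lambda^2,\qquad\mathsf n_j(\Gamma(\cdot-y))\lesssim\min\big(2^{j/2}\rho(y)^{-2},\,2^{-j/2}\rho(y)^{-1}\big).$$
The last bound sums over $j$ to $O(\rho(y)^{-3/2})$. So resampling $V(y)$ changes $Q(X)$ by $O(\lambda^2\rho(y)^{-3/2})$ in $L^2(\mathbb P)$.

Put $\tilde Q(x)=Q(X(x+\cdot))-\mathbb EQ(X)$, and let $\Pi_r$ average over the dyadic cubes of side $r$. By (8) and Minkowski's inequality,
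$$\mathbb E(\Pi_r\tilde Q(x))^2\lesssim\lambda^4\sum_y(r+|y|)^{-3}\lesssim\lambda^4\log(2\ell/r).$$
Decompose $u=1+\sum_{r<\ell}(\Pi_r-\Pi_{2r})u$. The $r$-th summand is constant on dyadic cubes of side $r$, and for regular $V$ it is $O((r/\ell)^{2/5})$. Translation invariance now gives
$$|\mathbb E[\varphi u(0)\tilde Q(0)]|=\big|\mathbb E\big[\varphi\,\overline{u\tilde Q}\big]\big|\lesssim\lambda^2\sum_{r\le\ell\text{ dyadic}}(r/\ell)^{2/5}\sqrt{\log(2\ell/r)}\lesssim\lambda^2.$$

**Conclusion.** Since $\mathbb E[\varphi u(0)]=\mathbb E\varphi$, Steps 2–4 show that
$$\mathbb E[\varphi u(0)(R-\gamma)]=\frac{\lambda^2\log\ell}{16\pi^2}\,\mathbb E\varphi+O(1/\ell).$$
Insert this in (14), together with $R^2=\gamma^2+2\gamma(R-\gamma)+O(\ell^{-4/5})$:
$$\mathbb E[\varphi E_0]=\Big(-\gamma\lambda^2+m_3\gamma^2\lambda^3-\frac{\lambda^4\log\ell}{16\pi^2}\Big)\mathbb E\varphi+O(\lambda^2/\ell).$$
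Finally, $\log\ell=2\log(1/\lambda)-\log(1/g)$ and $\lambda^4\log(1/g)\le\lambda^2/\ell$. ∎

**Proof of Theorem 3.** By (C2), Lemma 6 applies to $\varphi=\chi\cdot\max(-1,\min(\zeta,1))$. It gives $\mathbb E[\chi\min(\zeta^2,|\zeta|)]\lesssim g$.

Let $F=\chi\,(1-|\zeta|)_+$. Lemma 5 and Cauchy–Schwarz give $\mathbb EF\ge\frac34-C\sqrt g>\frac12$. By (C2) and (8), $\mathbb P(F=0)\le2e^{-c/g}$. If $F>0$, then $V$ is regular and $|\zeta|<1$. ∎

## 5. The density of states

Call a torus *flat* if it satisfies the conclusion of Theorem 3. On a flat torus, (9) shows that the $k$-th eigenvalue of $H_T-E_0$ is at least a quarter of that of $-\Delta$. So, for each $A$, at most $C_A$ eigenvalues of $H_T$ are $\le E_*+A\ell^{-2}$.

For $z\in(\ell/4)\mathbb Z^3$, let $B_z=z+(-\ell/4,\ell/4)^3$. Let $T_z$ be the cube $z+[-\ell/2,\ell/2)^3$ with periodic boundary conditions. The forms of $H$ and $H_{T_z}$ agree on functions supported in $B_z$.

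Choose $J_z$ supported in $B_z$ with $\sum_zJ_z^2=1$ and $|\nabla J_z|\lesssim1/\ell$. By (1) and the min–max principle,
$$\langle f,Hf\rangle\ge\sum_z\langle J_zf,H_{T_z}J_zf\rangle-C_1\ell^{-2}\|f\|_2^2,\qquad\mathcal N_\Lambda(E)\le\sum_{B_z\cap\Lambda\ne\emptyset}\mathcal N_{B_z}(E+C_1\ell^{-2}).\tag{19}$$

Fix a large constant $A_0$. Call a power of two $\ell$ *adapted to* $t$ if $A_0\le\ell^2t<4A_0$. There is $K_0\ge1$ such that, for $K_0\lambda^4\le t\le1$, Theorem 3 applies to the adapted $\ell$, with $1/g\asymp\sqrt t/\lambda^2$. We take $K\ge2K_0$.

**Lemma 7.** For $K_0\lambda^4\le t\le1$ and a cube $\Lambda$ of side $L$,
$$\|\mathcal N_\Lambda(E_*+t)\|_{L^2(\mathbb P)}\lesssim(1+L\sqrt t)^3,\qquad\mathbb E\mathcal N_\Lambda(E_*-t)\lesssim(1+L\sqrt t)^3e^{-c\sqrt t/\lambda^2}.$$

*Proof.* Let $\ell$ be adapted to $t$, and put $\mathcal N=\mathcal N_{B_z}(E_*+t+C_1\ell^{-2})$. Apply (19) to $B_z$ at a smaller scale $2^{-j}\ell\ge8$. If all $O(8^j)$ tori involved are flat, then $\mathcal N\le C8^j$. Hence
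$$\mathbb P(\mathcal N>C8^j)\lesssim8^je^{-c2^j}.$$
Since $\mathcal N\le\ell^3$ always, $\|\mathcal N\|_{L^2}\lesssim1$. The first claim now follows from (19).

For the second, $\mathcal N_{B_z}(E_*-t+C_1\ell^{-2})$ is at most $\mathcal N$ and vanishes when $T_z$ is flat. Apply Cauchy–Schwarz and (19). ∎

**A monotone coupling.** Let $0<p\le\frac12$. Independently at each site, with probability $p$, replace $V(x)$ by the maximum of $V(x)$ and an independent copy. Call the result $V^+$. Define $V^-$ in the same way with the minimum.

The variables $Z(x)=|V^\pm(x)-V(x)|$ are i.i.d., and $\mathbb P(Z(x)\ge c_0)\ge c_0p$ for some $c_0=c_0(\mu)>0$. The law of $V^\pm(x)$ has a density in $[1-p,1+p]$ with respect to $\mu$. So the likelihood ratio $\mathscr L$ on a cube $\Lambda$ satisfies
$$\mathbb E\mathscr L^2\le e^{p^2|\Lambda|}.\tag{20}$$

**Proof of Theorem 2.** The upper bounds follow from Lemma 7. In the tail bound, the constant prefactor is absorbed by taking $K$ large.

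For the lower bounds, let $\ell$ be adapted to $\tau$. The cubes $B_z$ with $z\in\ell\mathbb Z^3$ are disjoint and non-adjacent, so
$$N(E)\ge\ell^{-3}\,\mathbb P(\mathcal N_{B_0}(E)\ge1).$$
Let $0\le J\le1$ be supported in $B_0$, with $J=1$ on $B'=[-\ell/8,\ell/8]^3$ and $|\nabla J|\lesssim1/\ell$. If $T_0$ is flat, (9) bounds the Rayleigh quotient of $Ju$ by $E_*+C\ell^{-2}\le E_*+\tau$. This proves $N(E_*+\tau)\gtrsim\tau^{3/2}$.

For the tail, use $V^-$ with $p=A\tau/\lambda$, where $A$ is large and $\tau\le\lambda/(2A)$. Since $p\ell^3\gtrsim1/\lambda$, with probability at least $1/2$ the torus $T_0$ is flat for $V$ and $\sum_{B'}Z\ge cp\ell^3$. On that event, the Rayleigh quotient of $Ju$ for the potential $V^-$ is at most
$$E_*+\tau-c\lambda p\le E_*-\tau.$$
By Cauchy–Schwarz and (20), the original potential satisfies
$$\mathbb P(\mathcal N_{B_0}(E_*-\tau)\ge1)\ge\tfrac14e^{-p^2\ell^3}\ge e^{-C\sqrt\tau/\lambda^2}.\qquad∎$$

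## 6. A Wegner estimate uniform in $\lambda$

From now on $\mu$ has a bounded density. The classical Wegner estimate [13] states that
$$\mathbb P(\operatorname{dist}(E,\sigma(H_\Lambda))\le\delta)\lesssim\delta|\Lambda|/\lambda.$$

**Lemma 8.** Let $E\le E_*$, $n\ge1$ and $0<\eta\le1$. For a cube $\Lambda$ of side at most $n\lambda^{-2}$,
$$\mathbb P\big(\operatorname{dist}(E,\sigma(H_\Lambda))\le\eta\lambda^4\big)\lesssim n^5\eta^{1/8}.$$

*Proof.* For $\eta\le\lambda^4$, the classical estimate gives $Cn^3\eta\lambda^{-3}\le Cn^3\eta^{1/4}$. We prove the bound $Cn^5\eta$ for $\eta\ge\lambda^{1/2}$. The intermediate range follows by monotonicity, since there $\lambda^{1/2}\le\eta^{1/8}$.

Use $V^+=V+Z$ with $p=A\eta\lambda^3$, where $A$ is a large constant. We may assume $A^2\eta^2n^3\le1$, since otherwise the bound is trivial. Then $p^2|\Lambda|\le1$.

*Claim.* Outside an event of probability $O(n^3\eta)$,
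$$H_\Lambda+Z\ge E_*+c_2p,\tag{21}$$
where $c_2>0$ does not depend on $A$. Here $Z$ carries no factor $\lambda$.

To prove this, take small dyadic cubes of side $\asymp p^{-1/3}$, chosen so that each contains a site with $Z\ge c_0$ with probability at least $3/4$. Call a cube with such a site *occupied*. Sobolev's inequality bounds the oscillation of $f$ on a cube by $C\|\nabla f\|_2$. So on an occupied cube,
$$p\sum f^2\lesssim\max f^2\lesssim\sum|\nabla f|^2+\sum Zf^2.$$

Group the small cubes into large dyadic cubes of side $\asymp p^{-1/2}$. By Hoeffding's inequality, at least half of a given large cube is occupied, except with probability $e^{-cp^{-1/2}}$. On such a large cube, Poincaré's inequality gives
$$p\sum f^2\lesssim p\sum_{\text{occupied}}f^2+\sum|\nabla f|^2\lesssim\sum|\nabla f|^2+\sum Zf^2.$$

Let $\ell$ be $A_1$ times the side of a large cube, with $A_1$ a power of $2$. Suppose a torus of side $\ell$ is flat and all its large cubes are at least half occupied. Then (9) gives $H_T+Z\ge E_*-\ell^{-2}+cp$, with $c$ independent of $A_1$. For large $A_1$, (19) applied to $H+Z$ yields (21).

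Here $g\lesssim\lambda^{1/4}$. The total failure probability is therefore $\lesssim n^3\lambda^{-C}e^{-c\lambda^{-1/4}}\lesssim n^3\eta$, which proves the claim.

We now pass from lifting the bottom of the spectrum to lifting all low eigenvalues, an idea from [4]. By (21),
$$H_\Lambda+\lambda Z=(1-\lambda)H_\Lambda+\lambda(H_\Lambda+Z)\ge(1-\lambda)H_\Lambda+\lambda(E_*+c_2p).$$
Take $A>2/c_2$ and put $E'=E+\eta\lambda^4$. If the $k$-th eigenvalue of $H_\Lambda$ is at least $E-\eta\lambda^4$, then the $k$-th eigenvalue of $H_\Lambda+\lambda Z$ exceeds $E'$.

The difference $\mathcal N_\Lambda(E';V)-\mathcal N_\Lambda(E';V^+)$ is always nonnegative. It is at least $1$ when (21) holds and $H_\Lambda$ has an eigenvalue within $\eta\lambda^4$ of $E$. By Lemma 7 and (20), its expectation is
$$\mathbb E[\mathcal N_\Lambda(E')(1-\mathscr L)]\le\|\mathcal N_\Lambda(E_*+K_0\lambda^4)\|_{L^2}\big(e^{p^2|\Lambda|}-1\big)^{1/2}\lesssim n^{9/2}\eta.\qquad∎$$

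## 7. Localization

We run a multiscale analysis in the style of [6, 8], with all constants uniform in $\lambda$. Since $H\ge-M\lambda$, it suffices to consider $E\in[-2M\lambda,E_*-K\lambda^4]$. Put
$$\tau=E_*-E,\qquad s=\tau/\lambda^4\ge K,\qquad\xi=\lceil\tau^{-1/2}\rceil.$$

In this section $|\cdot|$ is the maximum norm. For $z\in\mathbb Z^3$, let $\hat\psi(z)$ be the $\ell^2$ norm of $\psi$ on the cell $\xi z+[0,\xi)^3$. Let $\Lambda_n(z)$ be the union of the cells $z'$ with $|z'-z|\le n$, and write $\Lambda_n=\Lambda_n(0)$. A *solution on* $\Lambda$ is a real function on $\mathbb Z^3$ with $(H-E)\psi=0$ on $\Lambda$.

Call $z$ *$(n,m)$-good* if every solution on $\Lambda_n(z)$ satisfies
$$\hat\psi(z)\le e^{-mn}\max_{|z'-z|\le n}\hat\psi(z').$$
Call $z$ *$n$-nonresonant* if every solution on $\Lambda_n(z)$ satisfies
$$\|\psi\|_{\ell^2(\Lambda_{n-2}(z))}\le e^{2\sqrt n}\max_{n-2\le|z'-z|\le n}\hat\psi(z').$$
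Both events depend only on the potential in $\Lambda_n(z)$.

**Lemma 9.** If $K$ is large and $n\ge s$, a point is $n$-nonresonant except with probability $O(n^5e^{-c\sqrt n})$.

*Proof.* Put $\delta=e^{-\sqrt n}\lambda^4$. Outside an event of the stated probability,
$$\operatorname{dist}(E,\sigma(H_{\Lambda_n}))>\delta,\qquad H_{\Lambda_n}\ge E-n\tau.$$
The first bound is Lemma 8. The second follows from Lemma 7 with $t=n\tau$ if $n\tau\le1$, and is trivial otherwise. Thus $q(f)=\langle f,(H-E+n\tau)f\rangle$ is nonnegative on complex functions supported in $\Lambda_n$.

Let $J=1$ on $\Lambda_{n-2}$ and $J=0$ outside $\Lambda_{n-1}$, with $|\nabla J|\lesssim1/\xi$. For real $f_1,f_2$ supported in $\Lambda_n$, expanding $e^{\pm i\nabla J}$ gives
$$0\le q\big(e^{\pm iJ}(f_1+if_2)\big)=q(f_1)+q(f_2)\mp2\langle f_1,[H,J]f_2\rangle+O(\tau)\big(\|f_1\|_2^2+\|f_2\|_2^2\big).$$
Put $q_1=q+C\tau\|\cdot\|_2^2$. Optimizing over the rescalings $(tf_1,f_2/t)$ yields
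$$|\langle f_1,[H,J]f_2\rangle|\le q_1(f_1)^{1/2}q_1(f_2)^{1/2}.\tag{22}$$

Let $\psi$ be a solution on $\Lambda_n$, and let $\Sigma=\Lambda_n\setminus\Lambda_{n-3}$. Choose $0\le J'\le1$ supported in the interior of $\Sigma$, with $|\nabla J'|\lesssim1/\xi$ and $J'=1$ at the endpoints of every edge where $\nabla J\ne0$. Put
$$f=J\psi,\qquad f_1=(H_{\Lambda_n}-E)^{-1}f,\qquad f_2=J'\psi.$$
Then $(H-E)f=[H,J]f_2$, so $\|f\|_2^2=\langle f_1,[H,J]f_2\rangle$. Moreover $q_1(f_1)\lesssim n\tau\delta^{-2}\|f\|_2^2$, and (1) gives $q_1(f_2)\lesssim n\tau\|\psi\|_{\ell^2(\Sigma)}^2$. By (22),
$$\|f\|_2\lesssim ns\,e^{\sqrt n}\|\psi\|_{\ell^2(\Sigma)}.$$
Since $K\le s\le n$ and $\Sigma$ has $O(n^2)$ cells, the lemma follows. ∎

**Lemma 10.** Let $n_0=\lceil s\rceil$ and $n_{k+1}=\lfloor n_k^{3/2}\rfloor$. There is an absolute constant $m>0$ such that, if $K$ is large, then for every $k$ a point is $(n_k,m)$-good with probability at least $1-n_k^{-20}$.

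*Proof. Initial scale.* Let $n=n_0$. By Lemma 7, $H_{\Lambda_n}\ge E+\tau/2$ except with probability $Cn^3e^{-c\sqrt s}\le n^{-20}$.

Take $J=J_0e^{-\kappa|x|/\xi}$ with $0<\kappa\le1$. Here $0\le J_0\le1$ equals $1$ on $\Lambda_{n-1}$, is supported in the interior of $\Lambda_n$, and has $|\nabla J_0|\lesssim1/\xi$. For a solution $\psi$, (1) gives
$$\tfrac\tau2\|J\psi\|_2^2\le\sum_e\psi_-\psi_+(\nabla J)^2\le C\kappa^2\tau\|J\psi\|_2^2+C\tau e^{-2\kappa n}\|\psi\|_{\ell^2(\Lambda_n)}^2.$$
For a small absolute $\kappa$, the first term on the right is absorbed. For large $K$, the origin is then $(n_0,\kappa_0)$-good with $\kappa_0=\kappa/2$.

*Induction.* Let $n=n_k$ and $n'=n_{k+1}$. Assume the probability bound for $(n,\kappa_k)$-goodness, where $\kappa_0/2\le\kappa_k\le\kappa_0$. Call a point bad if it is not $(n,\kappa_k)$-good.

Consider the event that, within $\{|z|\le n'\}$, no two bad points are more than $2n$ apart and all points are $(2n+3)$-nonresonant. By independence and Lemma 9, it fails with probability at most
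$$Cn^9n^{-40}+Cn^{10}e^{-c\sqrt n}\le(n')^{-20}.$$

On this event, let $\psi$ be a solution on $\Lambda_{n'}$ and put $F(r)=\max_{|z|\le r}\hat\psi(z)$. Let $z_0$ be a bad point with $|z_0|\le n'$, if there is one. For $r\le n'-n$ we claim that
$$F(r)\le e^{3\sqrt n-\kappa_kn}F(r+n),$$
unless $|z_0|-2n\le r<|z_0|+2n+3$.

Below this range, or if there is no bad point, all points with $|z|\le r$ are good. Above it, nonresonance at $z_0$ bounds $\hat\psi$ at every bad point by $e^{3\sqrt n}$ times its maximum on the shell $2n+1\le|z-z_0|\le2n+3$. That shell consists of good points with $|z|\le r$. This proves the claim.

At most five multiples of $n$ lie in the exceptional range, and there we use $F(r)\le F(r+n)$. Iterating shows that the origin is $(n',\kappa_{k+1})$-good, where
$$\kappa_{k+1}=(\kappa_k-3n^{-1/2})(1-6n/n')\ge\kappa_k-Cn_k^{-1/2}.$$
For large $K$, every $\kappa_k$ is therefore at least $m:=\kappa_0/2$. ∎

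**Proof of Theorem 1.** The constant $K$ is now fixed. We use two results of Aizenman, Schenker, Friedrich and Hundertmark [2], valid for bounded, compactly supported densities. Write $\mathcal G_\Lambda=(H_\Lambda-E)^{-1}$, and let $\partial\Lambda$ be the set of edges $(y,y')$ with $y\in\Lambda$ and $y'\notin\Lambda$.

- [2, Lemma 2.1] For $0<t<1$, $\mathbb E|\mathcal G_\Lambda(x,y)|^t\le C_t\lambda^{-t}$.
- [2, Theorem 1.2 and Appendix A] Let $t=1/5$. Suppose some finite $\Lambda\ni0$ satisfies
$$(1+C\lambda^{-t}|\partial\Lambda|)^2\sum_{(y,y')\in\partial\Lambda}\mathbb E|\mathcal G_\Lambda(0,y)|^t\le\tfrac12.\tag{23}$$
Then the $t$-th moments of the Green function at $E$ decay exponentially, with constants depending only on $\lambda,\mu,\Lambda$. Such decay, uniform on an energy interval, implies pure point spectrum there and the dynamical bound of Theorem 1.

Take $\Lambda=\Lambda_{n_k+1}$. For $y$ on its boundary, $\mathcal G_\Lambda(\cdot,y)$ is a solution on $\Lambda_{n_k}$. Split according to whether the origin is $(n_k,m)$-good, and use Cauchy–Schwarz on the bad event:
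$$\mathbb E|\mathcal G_\Lambda(0,y)|^t\le C_\lambda\big(n_k^3e^{-tmn_k}+n_k^{-10}\big).$$
The left side of (23) is thus at most $C_\lambda n_k^{-4}$. The constant is uniform in $E$, since $\xi\le\lambda^{-2}$.

Because $s\le2M\lambda^{-3}$, for any large $n_*=n_*(\lambda)$ and each $E$ there is a $k$ with $n_*\le n_k\le n_*^{3/2}$. Hence (23) holds at every energy under consideration, using only finitely many different cubes. This proves pure point spectrum and dynamical localization.

It remains to obtain the decay rate. Let $\mathcal S(V)$ be the set of those $E$ for which, for infinitely many $k$, some $z$ with $2n_k\le|z|\le6n_{k+1}$ is not $(n_k,m)$-good. By Lemma 10, Borel–Cantelli and Fubini, $\mathcal S(V)$ almost surely has Lebesgue measure zero. It does not depend on any single value $V(x)$.

Spectral averaging [20] states that
$$\int\langle\delta_x,1_{\mathcal S}(H)\delta_x\rangle\,dV(x)\le|\mathcal S|/\lambda$$
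for Borel sets $\mathcal S$ that do not depend on $V(x)$. So almost surely no eigenvalue lies in $\mathcal S(V)$.

Let $\psi$ be a real eigenfunction with eigenvalue $E\in I\setminus\mathcal S(V)$. If $k$ is large and $4n_k\le|z|<4n_{k+1}$, we may apply goodness $\lfloor|z|/(2n_k)\rfloor$ times, starting at $z$. This gives
$$\hat\psi(z)\le e^{-m|z|/4}\|\psi\|_2.$$
Since $\xi\asymp(E_*-E)^{-1/2}$, this is the claimed rate. ∎
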